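\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb R}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\CI{C^\infty}
\newcommand\cH{\mathcal H}
\newcommand\cU{\mathcal U}
\newcommand\cR{\mathcal R}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\sB{\mathsf B}
\newcommand\sD{\mathsf D}
\newcommand\sE{\mathsf E}
\newcommand\sZ{\mathsf Z}
\newcommand\vf{\mathsf f}
\newcommand\tp{\tilde p}
\newcommand\Op{\operatorname{Op}}
\newcommand\Cv{\operatorname{Cv}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\supp{\operatorname{supp}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\WF{\operatorname{WF}_{\mathrm{sc}}}
\newcommand\Epp{E_{\mathrm{pp}}(\sigma)}
\newcommand\Hac{\cH_{\mathrm{ac}}}
\DeclareMathOperator*\slim{s-lim}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
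\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Degenerate radial points]{Degenerate radial points and asymptotic completeness for symbolic potentials of order zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for $H=\Delta_g+V$, where $g$ is a scattering metric on a compact manifold with boundary $X$ and $V\in\CI(X)$ is real, without assuming that $V_0=V|_{\pa X}$ is Morse. We require only that the points where $V_0$ satisfies no \L ojasiewicz inequality form a totally disconnected set. This covers every real analytic or Morse--Bott $V_0$, every $V_0$ with isolated critical points, and every smooth $V_0$ when $\dim X=2$. The result holds in time-dependent form and at each energy that is not a critical value of $V_0$, Hessian thresholds included.

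A set of critical points carries a quantum channel exactly when its classical basin has positive measure. In particular, some critical points that are not local minima do carry channels. The hypothesis on $V_0$ cannot be omitted: we construct a smooth potential on $\RR^3$, homogeneous of degree zero near infinity, with scattering states that have no asymptotic direction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Schr\"odinger operators whose potential has a direction-dependent limit at infinity, in the setting of Hassell, Melrose and Vasy \cite{HMV1,HMV2}. Let $X$ be a compact manifold of dimension $n\ge2$ with boundary $Y$, let $g=dx^2/x^4+h/x^2$ be a scattering metric, and let $H=\Delta_g+V$ with $V\in\CI(X)$ real. The basic example is $\RR^n$ with a potential homogeneous of degree zero near infinity. Write $V_0=V|_Y$, let $K$ be the critical set of $V_0$, and let $\Cv=V_0(K)$, which is a compact null set by Sard's theorem.

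The direction of an escaping classical particle performs a damped motion in the potential $V_0$ and approaches $K$. The equilibria of this motion are the outgoing radial points. The analysis of \cite{HMV2} puts $H$ into normal form at each of them, and needs $V_0$ to be Morse. We replace that assumption by a much weaker one.

\begin{Def}\label{def:L}
A point $y_0$ is a \emph{\L ojasiewicz point} of $V_0$ if there is a nonincreasing function $\omega:(0,\infty)\to(0,\infty)$, integrable near $0$, such that
\[
\omega(|V_0(y)-V_0(y_0)|)\,|dV_0(y)|\ge1
\]
for all $y$ near $y_0$ with $V_0(y)\ne V_0(y_0)$. The remaining points form a closed set $Z\subset K$. Our hypothesis is
\begin{equation}\tag{L}
Z\text{ is totally disconnected (possibly empty).}
\end{equation}
\end{Def}

The set $Z$ is empty if $V_0$ is Morse--Bott, real analytic \cite{Loj}, or locally definable in an o-minimal structure \cite{Kur}. Condition (L) also holds whenever $K$ is countable, however flat $V_0$ may be there. For $n=2$ it always holds, since $Z$ lies in the boundary of the closed subset $K$ of a curve.

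\subsection{Previous results}
Herbst \cite{Her} showed in the Euclidean case that scattering states concentrate in critical directions. Agmon, Cruz-Sampedro and Herbst \cite{ACH} diagonalized $H$ on $\RR^n$ at high energy, with no condition on $K$. For Morse $V_0$, Herbst and Skibsted proved completeness in ranges of low and high energy \cite{HS1}, and the absence of channels at maxima and saddles \cite{HS2}. They point out in \cite{HS2} that this absence should reflect the rarity of the corresponding classical orbits. Mikami \cite{Mik} allows degenerate critical points with finitely many critical values. His reference operator contains the same $V_0$, so the channels are not described.

The closest results are those of \cite{HMV1}, for $n=2$, and of \cite{HMV2}. For Morse $V_0$ the latter paper proves the following.
\begin{itemize}
\item At an energy that is neither in $\Cv$ nor a Hessian threshold, the space $E^0_{\mathrm{ess}}(\sigma)$ of generalized eigenfunctions is unitarily parameterized by one copy of $L^2(\RR^{n-1})$ for each accessible local minimum (Theorem 10.1).
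\item A time-dependent form of completeness holds (Theorem 11.4), and only local minima carry channels (Corollary 11.7).
\end{itemize}
We know of no earlier description of the channels, beyond the high energy regime, when $V_0$ is not Morse.

\subsection{Results and structure of the paper}
Under (L) we prove the following.
\begin{itemize}
\item For every $\sigma>\min V_0$ outside $\Cv$, the leading asymptotics of generalized eigenfunctions give a unitary map of $E^0_{\mathrm{ess}}(\sigma)$ onto an explicit sum of $L^2$ spaces (Theorem~\ref{thm:stat}). At Hessian thresholds this is new for $n\ge3$ even if $V_0$ is Morse.
\item Every state in the absolutely continuous subspace $\Hac$ has an asymptotic velocity. Wave operators built from classical orbits exist and are complete (Theorem~\ref{thm:time}).
\item A Borel set of directions carries a channel if and only if the classical orbits converging to it have positive Liouville measure (Corollary~\ref{cor:channels}). An inflection point can carry a channel (Proposition~\ref{prop:inflection}).
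\end{itemize}
One would like these statements for every smooth $V_0$. Theorem~\ref{thm:counter} shows that the time-dependent one is then false, already when $Z$ lies in a circle. We do not give a general description of the states that accumulate on a nontrivial connected part of $Z$. Nor do we extend the full asymptotic expansions or the microlocal Morse decomposition of \cite{HMV2}; our results concern the $L^2$ theory.

Section~\ref{sec:radial} turns both problems into a damped semiclassical evolution whose Planck constant decays exponentially, as in the Caldirola--Kanai model. Section~\ref{sec:obs} constructs the asymptotic velocity. It quantizes the convergence argument of Haraux and Jendoubi \cite{HJ} (see also \cite{BBJ}), using monotone observables as in \cite{DG}. In Sections~\ref{sec:slow} and \ref{sec:model} we replace normal forms by a time-dependent isotropic manifold, obtained by the graph transform \cite{HPS}. The comparison dynamics is of WKB type along this manifold and quadratic across it, in the manner of Maslov \cite{Mas}. Since nothing is linearized, resonances play no role. Section~\ref{sec:transfer} passes from the model to the true evolution, and the last two sections return to $H$.

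\subsection{Results used from elsewhere}
We use the semiclassical calculus and the sharp G\aa rding inequality \cite{Zw}, the RAGE theorem \cite{DG}, and ellipticity and real principal type propagation in the scattering calculus \cite{Mel}. Mourre theory and the center-stable manifold theorem are recalled where needed.

\subsection{Notation}
We fix a collar in which $g=dr^2+r^2h(1/r)$, with $h(\cdot)$ a smooth family of metrics on $Y$; cf.\ \cite{JS}. To find one, solve $|d(x^{-1}+f)|_g^2=1$ with $f|_Y=0$. After division by $x^2$ this equation is noncharacteristic at $Y$. Then follow the gradient lines of $r=x^{-1}+f$. We extend $r$ smoothly and positively to the interior.

Operators act on half-densities, and $D=-i\pa$. In the collar
\[
H=D_r^2+H_Y(r),
\]
where $H_Y$ is a real self-adjoint semiclassical differential operator on $Y$ with parameter $1/r$ and principal symbol $|\mu|^2+V_0$. The variable dual to $r$ is $\nu$. Positive constants $c,C$ may change from line to line.

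\section{Radial points and damped dynamics}\label{sec:radial}

Throughout, $\hbar=e^{-s}$. We treat two cases in parallel. In each there is a manifold $M$ of dimension $d$, a Hilbert space $\cH$, and a family $U(s):\cH\to L^2(M)$ satisfying
\begin{equation}\label{eq:evol}
(\hbar D_s+P)U(s)=0.
\end{equation}
Here $P$ has Weyl symbol $p+\hbar p_1+O(\hbar^2)$ with $p,p_1$ real, and $UU^*=\mathrm{Id}$ over any given compact subset of $M$ once $s$ is large. Since $\hbar$ depends on $s$, the classical flow on $T^*M\ni(w,\xi)$ is generated by
\[
W=H_p-\xi\cdot\pa_\xi .
\]

\subsection{Large time: case (T)}
Let $M=(0,\infty)_\rho\times Y$ with the metric $d\rho^2+\rho^2h(0)$, let $\cH=L^2(X)$, and let $t=e^s$. Let $S_t$ restrict to the collar, pull back by $(\rho,y)\mapsto(t\rho,y)$, and multiply by $e^{-it\rho^2/4}$. By the pseudoconformal identity for $D_t+D_r^2$, the family $U(s)=S_te^{-itH}$ satisfies \eqref{eq:evol} over the collar with $P=\hbar^2D_\rho^2+H_Y(t\rho)$. Thus $p=|\xi|^2+V_0$, and the orbits of $W$ solve
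\[
\ddot w+\dot w=-2\nabla V_0(w).
\]
This is Newton's equation on the cone $M$, with position rescaled by $t$. The energy $\sE=|\xi+\rho\,d\rho/2|^2+V_0$ is the principal symbol of $S_tHS_t^*$, and the radial momentum is $\nu=\xi_\rho+\rho/2$. Direct computation gives
\begin{equation}\label{eq:nu}
W\sE=0,\qquad W\nu=2\rho^{-1}(|\xi|^2-\xi_\rho^2)\ge0,\qquad W\rho=2\nu-\rho.
\end{equation}
We put $\cU=\{\nu>0\}$.

\subsection{Fixed energy: case (S)}
Let $\sigma>\min V_0$, $\sigma\notin\Cv$, and put
\[
\nu_0=\min\{(\sigma-V_0(y))^{1/2}:y\in K,\ V_0(y)<\sigma\},\qquad\nu_1=\nu_0/7.
\]
Let $\operatorname{sq}$ be smooth, positive and nondecreasing on $\RR$, constant on $(-\infty,0]$, and equal to the square root on $[\nu_1^2,\infty)$. Take $M=Y$ and $r=e^s$. Then $B=\operatorname{sq}(\sigma-H_Y(r))$ is a bounded, invertible semiclassical operator with symbol $b=\operatorname{sq}(\sigma-V_0-|\mu|^2)$.

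Let $U(s)$ be the unitary propagator of $D_rv=Bv$ on $\cH=L^2(Y)$. So $P=-B$, $p=-b$ and $\xi=\mu$. We put $\cU=\{b>\nu_1\}$. The orbits of $W$ in $\cU$ are the bicharacteristics at infinity of $H-\sigma$ on which $\nu=b>\nu_1$.

\subsection{Common properties}
Write $p_0(w)=p(w,0)$ and $q=(|\xi|^2+|dp_0|^2)^{1/2}$. In both cases
\begin{equation}\label{eq:diss}
\pa_\xi p(w,0)=0,\qquad -Wp=\xi\cdot\pa_\xi p\ge c|\xi|^2
\end{equation}
locally uniformly in $\cU$. The \emph{radial set} is $\cR=\cU\cap\{q=0\}$. It is $(0,\infty)\times K$ in case (T), and $K\cap\{V_0<\sigma\}$ in case (S).

Call a real $a\in\CI_c(\cU)$ \emph{regular} if
\[
|Wa|\le C(q^2+q1_L)
\]
for some compact set $L\subset M$ of \L ojasiewicz points of $p_0$. Regular functions form an algebra.

\begin{lemma}\label{lem:class}
Let $\cU_0\subset\cU$ be compact.
\begin{enumerate}
\item There is $\kappa\in\CI_c(\cU;[0,1])$ with $\kappa=1$ near $\cU_0$ and $W\kappa\ge0$.
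\item There is a smooth $\ell$ with $W\ell\le-cq^2$ and $|\ell-p_0|\le Cq^2$ on $\cU_0$.
\item Under (L), each radial point has regular functions of arbitrarily small support that equal $1$ near it.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In case (S), take a nondecreasing function of $b$. In case (T), take $\kappa_1(\sE)\kappa_2(\nu)\kappa_3(\rho)$. Here $\kappa_1$ has compact support, and $\kappa_2$ is nondecreasing and supported in $\nu>0$. The function $\kappa_3\in\CI_c(0,\infty)$ rises to $1$, equals $1$ on an interval containing the values of $2\nu$ on $\supp\kappa_1\kappa_2$, and then falls. Now use \eqref{eq:nu}.

(2) We have $W\langle\xi,dp_0\rangle=-|dp_0|^2+O(|\xi|q)$. By \eqref{eq:diss} we may take $\ell=p+\eta\langle\xi,dp_0\rangle$ with $\eta>0$ small.

(3) A compact totally disconnected space has a basis of clopen sets. So there is $\chi_1\in\CI(Y)$ of small support, equal to $1$ near the given direction, with $\supp d\chi_1\cap Z=\emptyset$. Multiply it by a cutoff to small $|\xi|$ and, in case (T), by a cutoff in $\nu$. Applied to these two factors, $W$ gives $O(|\xi|^2)$. Finally $W\chi_1=O(|\xi|)$ is supported over \L ojasiewicz points of $p_0$.
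\end{proof}

\section{Asymptotic observables}\label{sec:obs}

We assume (L) in this section. Call a family $a=a(s)$, supported in a fixed compact subset of $T^*M$, \emph{admissible} if the derivatives of order $j$ of $a$ and $\pa_sa$ are $O(e^{js/4})$. Put
\[
\dot a=(\pa_s+W)a,\qquad\hat a(s)=U(s)^*\Op(a)U(s),
\]
where $\Op$ is a semiclassical Weyl quantization with compactly supported kernels. By the calculus in the class $S_{1/4}$,
\begin{equation}\label{eq:heis}
\pa_s\hat a=U^*\Op(\dot a)U+O(\hbar^{1/4}).
\end{equation}
Suppose that $a$ is real and $\dot a\ge-Ce^{-cs}$. By the sharp G\aa rding inequality, $\hat a$ is then a bounded increasing family up to a norm convergent term. So $\hat a(s)$ converges strongly.

\begin{lemma}\label{lem:dom}
If $a$ is regular, there is a real admissible $a^\sharp$ with $\dot a^\sharp\ge|Wa|-Ce^{-s/8}$.
\end{lemma}

\begin{proof}
Choose $\kappa=1$ on $\supp a$, and choose $\ell$ for $\supp\kappa$. There $|\ell-p_0|\le C_1q^2$. Let $w_0\in L$ and $E=p_0(w_0)$, and let $\omega$ be as in Definition~\ref{def:L} for $p_0$ at $w_0$. The numbers
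\[
c_j=e^{-j}\omega(e^{-j-2})+e^{-j/2}
\]
are summable, because $\omega$ is monotone and integrable near $0$. Let $\chi_0$ be smooth and nondecreasing, zero on $(-\infty,-2]$ and constant on $[2,\infty)$, with $\chi_0,\chi_0'\ge1$ on $[-1,1]$. Put
\[
G_s(\tau)=\sum_{j\ge0}c_j\,\chi_0(s/4-j)\,\chi_0(e^j\tau).
\]
This function is bounded, nonnegative, and nondecreasing in $s$ and $\tau$. Moreover $G_s'(\tau)\ge c_je^j$ if $j\le s/4$ and $|\tau|\le e^{-j}$. We claim that on $\supp\kappa$, over a neighbourhood of $w_0$,
\begin{equation}\label{eq:KL}
q\le Cq^2\bigl(1+G_s'(E-\ell)\bigr)+Ce^{-s/8}.
\end{equation}

We may assume that $q$ is small, so that $|E-\ell|\le1$. Let $j$ be the largest integer in $[0,s/4]$ with $|E-\ell|\le e^{-j}$. If $C_1q^2\ge e^{-j-2}$, then $qG_s'\ge qe^{j/2}\ge c$. Otherwise there are two possibilities. If $j>s/4-1$, then $q\le Ce^{-s/8}$. If not, then $|E-\ell|>e^{-j-1}$, so $|E-p_0|\ge e^{-j-2}$ and
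\[
qG_s'\ge\omega(e^{-j-2})|dp_0|\ge\omega(|p_0-E|)|dp_0|\ge1.
\]
This proves \eqref{eq:KL}.

Cover $L$ by finitely many such neighbourhoods, indexed by $i$. Put $G=C-\ell+\sum_iG^i_s(E_i-\ell)$, with $C$ so large that $G\ge0$ on $\supp\kappa$. There
\[
\dot G\ge cq^2\Bigl(1+\sum_i(G^i_s)'(E_i-\ell)\Bigr).
\]
Since $W\kappa\ge0$, a large multiple of $\kappa G$ has the required properties.
\end{proof}

\begin{prop}\label{prop:PVM}
Every orbit of $W$ in $\cU$ converges to a point of $\cR$. There is a projection-valued measure $\Pi$ on $\cR$ such that
\[
\slim_{s\to\infty}\hat a(s)=\Pi(a):=\int_\cR a\,d\Pi\qquad\text{for all }a\in\CI_c(\cU).
\]
\end{prop}

\begin{proof}
If $a$ is regular, the remark after \eqref{eq:heis} applies to $a^\sharp$ and to $a^\sharp+a$. Hence $\hat a$ converges strongly.

Next, $W(\kappa(C-\ell))\ge c\kappa q^2$. So $\langle\widehat{\kappa q^2}\psi,\psi\rangle$ is integrable in $s$ for each $\psi\in\cH$. Its derivative is bounded, so it tends to zero. For any $a\in\CI_c(\cU)$ and $\ep>0$, a suitable $\kappa$ satisfies $|a|^2\le(\sup_\cR|a|^2+\ep)\kappa+C_\ep\kappa q^2$. It follows that
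\[
\limsup_{s\to\infty}\|\hat a\psi\|\le\sup_\cR|a|\,\|\psi\|.
\]
By Lemma~\ref{lem:class}(3) and the Stone--Weierstrass theorem, regular functions restrict to a dense subalgebra of $C_0(\cR;\RR)$. Thus all the limits exist and depend only on $a|_\cR$. They are multiplicative, so they define a representation of $C_0(\cR)$, and hence $\Pi$.

An orbit in $\cU$ stays in some compact set $\{\kappa=1\}$. Along it $q\to0$, by the same argument. Every regular function has finite variation along it, by Lemma~\ref{lem:dom}. Regular functions separate the points of $\cR$, so the orbit converges.
\end{proof}

\section{Slow manifolds}\label{sec:slow}

At a radial point choose coordinates $w$ in which the $2$-jet of $p$ is
\[
p_2=p_0(0)+|\xi|^2+\tfrac12\sum_ja_jw_j^2.
\]
The $a_j$ are the Hessian eigenvalues of $V_0$ divided by $4\nu^2$, together with one extra zero in case (T). The linearization of $W$ has eigenvalues $-r_j$ and $-(1-r_j)$, where
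\[
r_j=\tfrac12-\sqrt{\tfrac14-2a_j}.
\]
A Hessian threshold is the case $a_j=1/8$. Order the coordinates so that $a_j<1/8$ exactly for $j\le k$. Write $w=(w',w'')\in\RR^k\times\RR^m$ and $\Lambda=\operatorname{diag}(r_1,\dots,r_k)$, and set
\[
r_+=\max(0,r_1,\dots,r_k),\quad\lambda=\tfrac12(\tfrac12-r_+),\quad\beta=\tfrac12-\lambda,\quad\ep=\lambda/100.
\]
If $k$ or $m$ vanishes, the corresponding space is a point of mass one.

A \emph{model} is a pair of real functions $\tp=p_2+p'$ and $\tp_1$ on $\RR^{2d}$, where $p'$ and $\tp_1$ are bounded with all their derivatives and $|\pa^2p'|\le\ep_1$. The constant $\ep_1$ will be small, depending on $p_2$. In this section and the next, orbits are those of $\tilde W=H_{\tp}-\xi\cdot\pa_\xi$.

In the coordinates $w'$ and $\zeta=(\xi'+\frac12\Lambda w',w'',\xi'')$, the flow reads
\[
\dot w'=W_1(w',\zeta),\qquad\dot\zeta=W_2(w',\zeta).
\]
For $p'=0$ we have $W_1=-\Lambda w'+2\zeta_1$, where $\zeta_1$ is the first block of $\zeta$, and $W_2=\sB_0\zeta$. The eigenvalues of $\sB_0$ have real part at most $-\frac12$. Choose an inner product, respecting the splitting $\RR^k\times\RR^{2m}$ of $\zeta$, in which $\langle\sB_0\zeta,\zeta\rangle\le(\ep-\frac12)|\zeta|^2$. This is the only place where a Jordan block at a Hessian threshold enters.

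\begin{lemma}\label{lem:graph}
Let $\ep_2>0$ be small, and let $\ep_1$ be small relative to $\ep_2$. For $s\ge0$, the time $s$ image of any plane $\{\zeta=\zeta_0\}$ is a graph $\zeta=\Psi(s,w')$ over $\RR^k$, and
\begin{equation}\label{eq:tame}
|\pa_{w'}\Psi|\le\ep_2,\qquad|\pa_{w'}^\alpha\Psi|\le C_\alpha e^{\beta(|\alpha|-1)s}\quad(|\alpha|\ge1).
\end{equation}
The velocity field $\vf=W_1(w',\Psi)$ satisfies $|\pa_{w'}\vf+\Lambda|\le C\ep_2$. Along every orbit,
\begin{equation}\label{eq:B}
\tfrac d{ds}(\zeta-\Psi)=\sB(\zeta-\Psi),\qquad|\sB-\sB_0|\le C\ep_2,
\end{equation}
where $\sB=\int_0^1(\pa_\zeta W_2-\pa_{w'}\Psi\,\pa_\zeta W_1)(w',\Psi+\tau(\zeta-\Psi))\,d\tau$.
\end{lemma}

\begin{proof}
Consider tangent vectors on the boundary of the cone $|\delta\zeta|\le\ep_2|\delta w'|$. There the logarithmic derivative of $|\delta\zeta|$ is at most $\ep-\frac12+C\ep_1/\ep_2$, while that of $|\delta w'|$ is at least $-r_+-C\ep_2$. So the cone is forward invariant. The induced map on $w'$ then has a differential with bounded inverse, and is a diffeomorphism of $\RR^k$ by Hadamard's theorem. This gives the graph and the first bound.

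The graph satisfies $\pa_s\Psi+\pa_{w'}\Psi\,\vf=W_2(w',\Psi)$, which implies \eqref{eq:B}. From now on take $C\ep_2\le\ep$. Differentiate the equation $j\ge2$ times. Along orbits we get a linear equation for $\pa^j\Psi$ with growth rate at most
\[
-\tfrac12+2\ep+j(r_++\ep)<\beta(j-1).
\]
Its source consists of terms $\pa^i\Psi\,\pa^{j+1-i}\vf$ with $2\le i<j$, and of chain rule terms containing at least two differentiated factors. By induction these are $O(e^{\beta(j-1)s})$, which proves \eqref{eq:tame}.
\end{proof}

Let $\gamma_\theta(s)=(w_\theta(s),\xi_\theta(s))$ be the orbit starting at $w'=\theta$, $\zeta=0$. The \emph{slow manifold} is $I_s=\{\gamma_\theta(s):\theta\in\RR^k\}$. For a Borel set $S\subset\RR^{2d}$, put
\[
\Theta_S=\{\theta:\gamma_\theta(\infty)\text{ exists and lies in }S\}.
\]

\begin{lemma}\label{lem:holonomy}
The set $\Theta_S$ is null in $\RR^k$ if and only if the points whose orbits converge to a point of $S$ form a null set in $\RR^{2d}$.
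\end{lemma}

\begin{proof}
Use the indices $0$ and $1$ for the planes $\zeta=0$ and $\zeta=\zeta_0$. Let $\varphi^i_s$ be the flow of $\vf^i$ from time $0$. By \eqref{eq:B},
\[
|\Psi^1-\Psi^0|+|\vf^1-\vf^0|\le Ce^{(2\ep-1/2)s}.
\]
Interpolation with \eqref{eq:tame} gives $|\pa_{w'}(\vf^1-\vf^0)|\le Ce^{-cs}$.

The backward flow of $\vf^0$ from $s'$ to $s$ has Lipschitz constant at most $e^{\beta(s'-s)}$. Hence $\pi_s=(\varphi_s^0)^{-1}\varphi^1_s$ converges uniformly to a map $\pi_\infty$, and
\[
|\varphi^0_s(\pi_\infty\theta)-\varphi^1_s(\theta)|\le C\int_s^\infty e^{\beta(s'-s)}e^{(2\ep-1/2)s'}ds'\to0.
\]
So the orbit of $(\theta,\zeta_0)$ is asymptotic to $\gamma_{\pi_\infty\theta}$.

Write $(\varphi^i_s)_*d\theta=e^{m_i}dw'$, so that $(\pa_s+\vf^i\cdot\pa)m_i=-\operatorname{div}\vf^i$. Differentiating and using $r_++\ep<\beta$ gives $|\pa m_0|\le Ce^{\beta s}$. Therefore
\[
(\pa_s+\vf^1\cdot\pa)(m_1-m_0)=-\operatorname{div}(\vf^1-\vf^0)-(\vf^1-\vf^0)\cdot\pa m_0=O(e^{-cs}).
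\]
It follows that $C^{-1}d\theta\le(\pi_s)_*d\theta\le C\,d\theta$. These bounds pass to the uniform limit $\pi_\infty$. The slice $\zeta=\zeta_0$ of the set in question is $\pi_\infty^{-1}\Theta_S$, so Fubini's theorem completes the proof.
\end{proof}

\section{Asymptotic completeness for the model}\label{sec:model}

Let $\tilde U(s)$ be the propagator from time $0$ of $\hbar D_s+\tilde P$ on $L^2(\RR^d)$, where $\tilde P=(\tp+\hbar\tp_1)^w$. It is unitary and preserves Schwartz functions. A subscript $I$ denotes the restriction of a function to $I_s$, regarded as a function of $(s,w')$. For example, $\vf=(\pa_{\xi'}\tp)_I$.

\subsection{The comparison dynamics}
Define the action $\phi(s,w')$ by $\phi(0,w')=-\frac14\Lambda w'\cdot w'$ and
\begin{equation}\label{eq:action}
\tfrac d{ds}(e^s\phi)=e^s(\xi\cdot\pa_\xi\tp-\tp)\quad\text{along }\gamma_\theta.
\end{equation}
The Lie derivative of $\xi\cdot dw$ along $\tilde W$ is $d(\xi\cdot\pa_\xi\tp-\tp)-\xi\cdot dw$. Hence $d\phi=\xi\cdot dw$ on $I_s$. Put $\Phi=\phi+\xi''_I\cdot(w''-w''_I)$, and define a unitary map $T=T(s)$ by
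\[
(Tv)(w)=\hbar^{-m/4}e^{i\Phi/\hbar}\,v\bigl(w',\hbar^{-1/2}(w''-w_I'')\bigr).
\]
Denote the second argument of $v$ by $z\in\RR^m$, and set
\[
\sZ=(z,D_z),\qquad\sD=\hbar^{1/2}D_{w'},\qquad(\Gamma\sZ)_j=\pa_{w'_j}\xi_I''\cdot z-\pa_{w'_j}w_I''\cdot D_z.
\]
Let $\mathsf H$ be the Hessian of $\tp$ in $(\xi',w'',\xi'')$, restricted to $I_s$. With $\re$ denoting the symmetric part of an operator, put
\[
Q(s,w')=\tfrac12\re(z\cdot D_z)+\tfrac12(\Gamma\sZ,\sZ)\cdot\mathsf H(\Gamma\sZ,\sZ)+(\tp_1)_I,
\qquad L_0=\re(\vf\cdot D_{w'})+Q.
\]
The operator $Q$ is quadratic in $\sZ$. Let $\mathcal M_\theta(s)$ be the propagator of $D_s+Q(s,w'_\theta(s))$ on $L^2(\RR^m)$; it is metaplectic up to a phase. The propagator $U_0$ of $D_s+L_0$ is then
\[
(U_0(s)F)(w'_\theta(s),\cdot)=|\det\pa_\theta w'_\theta(s)|^{-1/2}\mathcal M_\theta(s)F(\theta,\cdot).
\]
The \emph{comparison dynamics} is the unitary family
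\begin{equation}\label{eq:J}
J(s)=T(s)U_0(s):L^2(\RR^k_\theta;L^2(\RR^m))\to L^2(\RR^d).
\end{equation}
It is determined by the orbits $\gamma_\theta$ and the linearized flow along them.

\subsection{Existence and completeness}

\begin{thm}\label{thm:model}
If $\ep_1$ is small enough, then $\slim_{s\to\infty}\tilde U(s)^*J(s)$ exists and is unitary. For $a\in\CI_c(\RR^{2d})$,
\begin{equation}\label{eq:classical}
J(s)^*a^wJ(s)-a(\gamma_\theta(s))\to0\quad\text{strongly}.
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: symbols.} Let
\[
N=\hbar^{-1/2}(\zeta-\Psi)=\hbar^{-1/2}(\xi'-\xi'_I,\ w''-w''_I,\ \xi''-\xi''_I).
\]
Let $\cS^l$ be the class of symbols with $|\pa^\alpha a|\le C_\alpha\hbar^{-|\alpha|/2}\langle N\rangle^l$. After scaling $(w,\xi)$ by $\hbar^{1/2}$, this is the standard class with order function $\langle N\rangle^l$ and Planck constant one. By \eqref{eq:tame}, the scaled first derivatives of $N$ lie in $\cS^0$. Hence, for $a\in\cS^l$, the Weyl products of $a$ with $N_j$ differ from $aN_j$ by elements of $\cS^l$.

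Let $\|v\|_l$ be the sum of the $L^2$ norms of all products of at most $l$ operators $N_j^w$ applied to $v$. Write $a=a\langle N\rangle^{-2}+\sum_j(aN_j\langle N\rangle^{-2})N_j$. Induction on $l$ and the Calder\'on--Vaillancourt theorem then give
\begin{equation}\label{eq:CV}
\|a^wv\|\le C\|v\|_l,\qquad a\in\cS^l,\ l\ge0.
\end{equation}
We also note, from \eqref{eq:tame}, that the scaled derivatives of positive order of $\Gamma$, $\mathsf H$, $\sB$, $\pa_{w'}\vf$ and $(\tp_1)_I$ are $O(\hbar^\lambda)$.

\emph{Step 2: conjugation.} Expand $\tp$ in $(\xi',w'',\xi'')$ about $I_s$, and put
\[
P_2=\tp_I+\hbar(\tp_1)_I+\hbar^{1/2}\re\bigl((\pa\tp)_I\cdot N^w\bigr)+\tfrac\hbar2N^w\cdot\mathsf HN^w.
\]
The linear term has exactly the Weyl symbol $\hbar^{1/2}(\pa\tp)_I\cdot N$, because $N$ is affine in $\xi$. Reordering the quadratic term costs $\hbar^{3/2}\cS^2$, because the scaled derivatives of $\mathsf H$ are in fact $O(\hbar^{1/2})$. By Taylor's formula, therefore,
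\[
\tilde P=P_2+\hbar^{3/2}\mathcal E^w,\qquad\mathcal E\in\cS^3.
\]
Using $d\phi=\xi\cdot dw$ on $I_s$, we compute
\begin{align*}
T^{-1}N^wT&=(\sD+\Gamma\sZ,\sZ),\\
T^{-1}\hbar D_sT&=\hbar D_s+\phi+\pa_s\phi-\xi_I''\cdot\pa_sw_I''\\
&\quad+\hbar^{1/2}\bigl((\xi''_I+\pa_s\xi_I'')\cdot z-\pa_sw''_I\cdot D_z\bigr)+\tfrac\hbar2\re(z\cdot D_z).
\end{align*}
In $T^{-1}(\hbar D_s+P_2)T$, the terms of order $\hbar^0$ cancel by \eqref{eq:action}. The terms of order $\hbar^{1/2}$ linear in $\sZ$ cancel because
\[
(\pa_s+\vf\cdot\pa_{w'})(w_I'',\xi_I'')=\bigl((\pa_{\xi''}\tp)_I,\ -\xi''_I-(\pa_{w''}\tp)_I\bigr).
\]
What remains is
\begin{equation}\label{eq:conj}
T^{-1}(D_s+\hbar^{-1}\tilde P)T=D_s+L_0+L_1+\hbar^{1/2}T^{-1}\mathcal E^wT,
\end{equation}
where
\[
L_1=\tfrac12(\sD,0)\cdot\mathsf H(\sD,0)+\re\bigl((\sD,0)\cdot\mathsf H(\Gamma\sZ,\sZ)\bigr).
\]
Up to equivalence, $\|Tv\|_l$ is the sum of the norms of the words of length at most $l$ in $\sD,\sZ$ applied to $v$. We denote this sum by $|v|_l$.

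We now estimate two kinds of function:
\begin{itemize}
\item[(a)] $v=T^{-1}\tilde U(s)v_0$, with $v_0$ Schwartz;
\item[(b)] $v=U_0(s)F$, with $F\in\CI_c(\RR^d)$.
\end{itemize}

\emph{Step 3: slow growth.} We claim that in both cases
\begin{equation}\label{eq:growth}
|v|_l\le C_le^{6l\ep s}.
\end{equation}
In case (a), \eqref{eq:B} and the Weyl calculus give
\[
[\pa_s+i\hbar^{-1}\tilde P,N^w]=(\sB^w+\tfrac12)N^w+\Op\cS^0.
\]
Indeed, the remainder beyond the Poisson bracket involves only third scaled derivatives of $\hbar^{-1}\tp$ and of $N$, and these are bounded. For $\ep_2$ small, the Calder\'on--Vaillancourt theorem gives $\|\sB^w-\sB_0\|\le2\ep+C\hbar^\lambda$. Commutators of $N^w$ with $\Op\cS^0$ lie in $\Op\cS^0$. So the tensor $v_l=(N^w)^{\otimes l}Tv$ satisfies
\[
\tfrac d{ds}\|v_l\|\le l(3\ep+C\hbar^\lambda)\|v_l\|+C\|Tv\|_{l-1}.
\]
Induction on $l$ gives \eqref{eq:growth}.

In case (b), we have $[\pa_s+iL_0,\sZ]=\mathsf A\sZ$. The matrix $\mathsf A(s,w')$ is within $C\ep_2$ of the $\RR^{2m}$ block of $\sB_0+\frac12$. Also
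\begin{equation}\label{eq:commD}
[\pa_s+iL_0,\sD]=-\bigl(\tfrac12+(\pa_{w'}\vf)^T\bigr)\sD+O(\hbar^\lambda)\{\text{words of length}\le2\text{ in }\sZ\}.
\end{equation}
The symmetric part of the matrix in \eqref{eq:commD} is at most $-\frac12+r_++\ep\le-\lambda$. Thus $\sZ^{\otimes i}\sD^{\otimes j}v$ has growth rate at most $2i\ep-j\lambda$. Its source consists of words with at most $i+2$ factors $\sZ$ and fewer than $j$ factors $\sD$. By induction on $j$, its norm is $O(e^{3(i+2j)\ep s})$. This proves \eqref{eq:growth} in case (b).

\emph{Step 4: decay.} The operator $L_1$ is symmetric, and $[L_1,\sD]$ is $O(\hbar^\lambda)$ times words of length at most two. So in both cases \eqref{eq:CV}, \eqref{eq:conj} and \eqref{eq:commD} give
\[
\tfrac d{ds}\|\sD v\|\le-\lambda\|\sD v\|+C\hbar^\lambda|v|_4.
\]
Hence $\|\sD v\|\le Ce^{(24\ep-\lambda)s}$. If $A$ is a component of $\sD$ or $\sZ$, then
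\[
\|A\sD_jv\|^2=\langle A^2\sD_jv,\sD_jv\rangle\le|v|_3\|\sD v\|\le Ce^{(42\ep-\lambda)s}.
\]
Since $\ep=\lambda/100$, we conclude that
\begin{equation}\label{eq:cook}
\|(L_1+\hbar^{1/2}T^{-1}\mathcal E^wT)v\|\le Ce^{-cs}.
\end{equation}
By \eqref{eq:conj}, the left side is the norm of the $s$-derivative of $J^*\tilde Uv_0$ in case (a), and of $\tilde U^*JF$ in case (b). So the unitary family $\tilde U^*J$ and its adjoint both converge strongly, and the limit is unitary.

Finally, $a-a_I\in\hbar^{1/2}\cS^1$. So \eqref{eq:classical} follows from \eqref{eq:CV} and \eqref{eq:growth}.
\end{proof}

\section{From the model to the true evolution}\label{sec:transfer}

At a radial point, take
\[
p'=\chi_0(w/\delta)\chi_0(\xi/\delta)(p-p_2),
\]
where $\chi_0\in\CI_c(\RR^d)$ equals $1$ near $0$, and cut off $p_1$ in the same way to get $\tp_1$. For small $\delta$ this is a model to which Theorem~\ref{thm:model} applies. It satisfies \eqref{eq:diss} on all of $\RR^{2d}$. It agrees with $(p,p_1)$ on a product neighbourhood $\cN\subset\cU$ of the radial point. Let $\chi$ be a cutoff in the coordinate chart that equals $1$ over $\cN$.

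The \emph{basin} of $S\subset\cR$ is the set of points of $\cU$ whose $W$-orbit converges to a point of $S$.

\begin{thm}\label{thm:local}
Assume (L). Each radial point has a neighbourhood $O$ in $\cR$ such that, for every Borel set $S\subset O$, the limit
\[
\Omega=\slim_{s\to\infty}U(s)^*\chi J(s)
\]
exists on $L^2(\Theta_S;L^2(\RR^m))$ and maps this space unitarily onto $\Ran\Pi(S)$. Moreover, $\Pi(S)=0$ if and only if the basin of $S$ is null.
\end{thm}

\begin{proof}
Choose a regular $a$, supported in $\cN$, with $a=1$ near a neighbourhood $O$ of the point in $\cR$. Let $a^\sharp$ be given by Lemma~\ref{lem:dom}.

We first find a counterpart $\tilde a^\sharp$ for the model. The model flow is linear outside a compact set. Split $\RR^{2d}$ into the unstable subspace of this linear flow and its spectral complement. A zero eigenvalue is semisimple, and there are no other imaginary eigenvalues. So there are Euclidean norms on the two summands that are respectively nondecreasing and nonincreasing along the linear flow. Let $\kappa_u$ and $\kappa_c$ be cutoffs to large balls in these norms. Then $\tilde W\kappa_u\le0\le\tilde W\kappa_c$.

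Construct $G\ge0$ as in Lemma~\ref{lem:dom}, for the model, on the compact set $\supp\kappa_u\kappa_c$. For large $C$,
\[
(\pa_s+\tilde W)\bigl(\kappa_u\kappa_cG+C(1-\kappa_u)\bigr)\ge\kappa_u\kappa_c(\pa_s+\tilde W)G.
\]
So a multiple $\tilde a^\sharp$ of the function in parentheses satisfies the conclusion of Lemma~\ref{lem:dom} for $\tilde W$. Formula \eqref{eq:heis} holds also for the noncompactly supported term $\kappa_u$. Indeed, it is exact for the quadratic part of $\tp$, and $\kappa_u$ and $\tilde W\kappa_u$ are bounded with all derivatives.

Put $A(s)=U^*\chi a^w\tilde U$, and consider on $\cH\oplus L^2(\RR^d)$ the bounded self-adjoint family
\[
\begin{pmatrix}U^*\Op(a^\sharp)U&A\\A^*&\tilde U^*(\tilde a^\sharp)^w\tilde U\end{pmatrix}.
\]
Let $a_1$ be $((Wa)^2+\hbar^{1/2})^{1/2}$ times a cutoff in $\cN$ equal to $1$ on $\supp a$. Up to an integrable error, the derivative of this family is obtained by quantizing
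\[
\begin{pmatrix}\dot a^\sharp-a_1&0\\0&(\pa_s+\tilde W)\tilde a^\sharp-a_1\end{pmatrix}
+\begin{pmatrix}a_1&Wa\\Wa&a_1\end{pmatrix}
\]
and conjugating by $U\oplus\tilde U$. The entries of the first matrix are at least $-Ce^{-s/8}$. The second matrix is supported in $\cN$, and a constant rotation turns it into $\operatorname{diag}(a_1\pm Wa)\ge0$. By the sharp G\aa rding inequality, the family is increasing up to a norm convergent term. Hence both $A(s)$ and $A(s)^*$ converge strongly. By Theorem~\ref{thm:model},
\[
\Omega_a=\slim_{s\to\infty}U^*\chi a^wJ
\]
exists, and the adjoints converge strongly too.

Because of $\tilde a^\sharp$, the limit $a_\infty(\theta)=\lim a(\gamma_\theta(s))$ exists for every $\theta$. If it is nonzero, then $\gamma_\theta$ eventually stays in $\cN$. It is then an orbit of $W$, and so converges by Proposition~\ref{prop:PVM}. That proposition and \eqref{eq:classical} give
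\[
\Omega_a^*\Omega_a=a_\infty^2,\qquad\Omega_a\Omega_a^*=\Pi(a^2),\qquad\Pi(a')\Omega_a=\Omega_a\,a'(\gamma_\theta(\infty))
\]
for all $a'\in\CI_c(\cN)$. In the last identity the multiplier is needed only where $a_\infty\ne0$. That identity extends to bounded Borel functions, so $\Pi(S)\Omega_a=\Omega_a1_{\Theta_S}$. Since $a=1$ on $S$, this operator is a partial isometry with initial projection $1_{\Theta_S}$ and final projection $\Pi(S)$. For $F$ supported over $\Theta_S$, \eqref{eq:classical} gives $(1-a^w)JF\to0$. So $\Omega F=\Omega_aF$.

In particular, $\Pi(S)=0$ if and only if $\Theta_S$ is null. Consider the points whose forward orbit stays in $\cN$ and converges to a point of $S$. This set is the same for both flows, and each basin is the union of its preimages under the flow at integer times. Lemma~\ref{lem:holonomy} now gives the last assertion.
\end{proof}

Partition $\cR$ into countably many Borel sets $S_j$, each contained in a neighbourhood as in the theorem. In case (S) finitely many suffice. Let $J_j,\chi_j,\Theta_j,m_j,\Omega_j$ be the corresponding objects. Then
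\begin{equation}\label{eq:sum}
\bigoplus_j\Omega_j:\ \mathcal K=\bigoplus_jL^2(\Theta_j;L^2(\RR^{m_j}))\longrightarrow\Ran\Pi(\cR)\quad\text{is unitary.}
\end{equation}
It remains to identify $\Ran\Pi(\cR)$ in the two cases.

\section{Parameterization of the generalized eigenspaces}\label{sec:stat}

We begin with two inequalities that are also needed in Section~\ref{sec:time}. Following the idea of the conjugate operator in \cite{ACH}, let $\varphi>0$ be smooth and equal to $r(1-\eta V_0)$ near infinity, with $\eta>0$ small. Let $d_\perp u$ be the part of $du$ orthogonal to $dr$, and let $|dV_0|$ be computed in the metric $h(0)$. Both are cut off to the collar. Put
\[
e(u)=\int r^{-1}(|du|^2+|u|^2).
\]

\begin{lemma}\label{lem:ineq}
Pointwise on the interior of $X$,
\begin{multline}\label{eq:convex}
\varphi\bigl(4\nabla^2\varphi(du,d\bar u)-2\langle d\varphi,dV\rangle|u|^2\bigr)\\
\ge c\bigl(|d_\perp u|^2+|dV_0|^2|u|^2\bigr)-Cr^{-1}\bigl(|du|^2+|u|^2\bigr).
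\end{multline}
For $\sigma\notin\Cv$,
\begin{equation}\label{eq:coerc}
\|u\|^2\le C_\sigma\bigl(\|(H-\sigma)u\|^2+\|du\|^2+\||dV_0|u\|^2+e(u)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Modulo terms of size $O(r^{-2})$, we have
\[
\nabla^2\varphi=r\bigl((1-\eta V_0)h(0)-\eta\nabla^2_{h(0)}V_0\bigr),\qquad\langle d\varphi,dV\rangle=-\eta r^{-1}|dV_0|^2.
\]
This gives \eqref{eq:convex}. Next choose $\chi\in\CI(X)$ equal to $\operatorname{sgn}(V_0-\sigma)$ on $K$. By compactness, $\chi(V-\sigma)\ge c-C|dV_0|^2-C/r$. Integrating $\re\langle(H-\sigma)u,\chi u\rangle$ by parts gives \eqref{eq:coerc}.
\end{proof}

For the rest of this section we are in case (S). Let $\Epp$ be the space of $L^2$ eigenfunctions with eigenvalue $\sigma$. The next lemma is in \cite{HMV1} for Morse $V_0$. We check that it holds for every smooth $V_0$.

\begin{lemma}\label{lem:LAP}
The space $\Epp$ is finite dimensional and consists of Schwartz functions. For $l>\frac12$, the limits $R(\sigma\pm i0)$ of the resolvent exist as bounded maps $r^{-l}L^2\ominus\Epp\to r^lL^2$. If $f\perp\Epp$ is Schwartz, then
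\[
\WF(R(\sigma+i0)f)\subset\{\nu^2+|\mu|^2+V_0=\sigma,\ \nu\ge\nu_0\}.
\]
\end{lemma}

\begin{proof}
Let $A=i[\Delta_g,\varphi^2/2]$. Its unitary group preserves the domain of $H$, and all iterated commutators of $H$ with $A$ are $H$-bounded. Since $\nabla^2(\varphi^2/2)=d\varphi^2+\varphi\nabla^2\varphi$, Lemma~\ref{lem:ineq} gives
\[
\langle i[H,A]u,u\rangle\ge c\|u\|^2-C\|(H-\sigma)u\|^2-Ce(u).
\]
This is a Mourre estimate at $\sigma$. Under these conditions, $\Epp$ is finite dimensional \cite{Mou} and lies in the domain of every power of $A$ \cite{Cat}. If $\Epp=0$, the limits $\langle A\rangle^{-l}R(\sigma\pm i0)\langle A\rangle^{-l}$ exist in norm \cite{Mou,PSS}, and hence so do the limits with weights $r^{-l}$.

Along a bicharacteristic $\nu$ is nondecreasing, and each end accumulates at points with $\mu=0$ and $dV_0=0$. At such points $|\nu|\ge\nu_0$ and $A/r$ is elliptic. So an eigenfunction has no wavefront set there, and by propagation it has none at all. Adding the projection onto $\Epp$ to $H$ preserves the conditions above and removes the eigenvalue. This proves the first two assertions.

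For the last, we use the incoming estimate of \cite{Mel}. Let $u_\delta=R(\sigma+i\delta)f$ with $\delta>0$; this is a Schwartz function. For $Q\ge0$,
\[
-\langle i[H,Q]u_\delta,u_\delta\rangle\le2|\langle Qu_\delta,f\rangle|.
\]
Take $Q$ with symbol $r^{2l'+1}\chi(\nu)^2$ times an energy cutoff, where $l'>-\frac12$ and $\chi\ge0$ is nonincreasing and supported in $\nu<0$. On the energy cutoff, the principal symbol of $i[H,Q]$ is
\[
r^{2l'}\bigl(2(2l'+1)\nu\chi^2+4|\mu|^2\chi\chi'\bigr)\le-cr^{2l'}\chi^2.
\]
So a uniform microlocal $L^2$ bound on $r^{l'-1/2}u_\delta$ in $\{\nu<0\}$ gives one on $r^{l'}u_\delta$. By induction, $R(\sigma+i0)f$ has no wavefront set in $\{\nu<0\}$. A backward bicharacteristic from $\{\nu<\nu_0\}$ enters that region, so propagation finishes the proof.
\end{proof}

Put $\Sp(\sigma)=(2\pi i)^{-1}(R(\sigma+i0)-R(\sigma-i0))$. Let $E^0_{\mathrm{ess}}(\sigma)$ be the completion of the space of eigenfunctions $\Sp(\sigma)f$, with $f\perp\Epp$ Schwartz, in the norm $(\pi\langle\Sp(\sigma)f,f\rangle)^{1/2}$. For Morse $V_0$ this is the space of \cite[Section~10]{HMV2}, with the norm multiplied by a constant. Below, $u(r)$ is a half-density on $Y$, so the usual factor $r^{(n-1)/2}$ is built in.

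\begin{thm}\label{thm:stat}
Assume (L), and let $\sigma>\min V_0$ with $\sigma\notin\Cv$. Let $f\perp\Epp$ be Schwartz and let $u=R(\sigma+i0)f$. There is a unique $(F_j)\in\mathcal K$ such that
\begin{equation}\label{eq:asymp}
\Bigl\|(\sigma-V_0)_+^{1/4}u(r)-\sum_j\chi_jJ_j(\log r)F_j\Bigr\|_{L^2(Y)}\to0\qquad(r\to\infty).
\end{equation}
The map $\Sp(\sigma)f\mapsto(F_j)$ extends to a unitary map $M_+(\sigma):E^0_{\mathrm{ess}}(\sigma)\to\mathcal K$.
\end{thm}

\begin{proof}
Put $B_1=B+iB^{-1/2}\pa_r(B^{1/2})$. Then $B_1^2=B^2+i\pa_rB_1+O(r^{-2})$, so
\begin{equation}\label{eq:factor}
H-\sigma=(D_r+B_1)B^{-1/2}(D_r-B)B^{1/2}+(H_Y-\sigma+B^2)+O(r^{-2}).
\end{equation}
The second term on the right is microlocally trivial over $\cU$.

Fix $l\in(\frac12,\frac34)$. Call $u$ \emph{outgoing} if $(H-\sigma)u\in r^{-l}L^2$ and $\|(D_r-B)B^{1/2}u\|_{L^2(Y)}$ is integrable in $r$ near infinity. By Duhamel's formula, the limit
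\[
[u]=\lim_{r\to\infty}U(\log r)^*B^{1/2}u(r)
\]
then exists. Also $(D_r-B)u\to0$ along a sequence of radii. So for outgoing $u_i$, with $f_i=(H-\sigma)u_i$, Green's formula gives
\begin{equation}\label{eq:green}
\langle u_1,f_2\rangle-\langle f_1,u_2\rangle=2i\langle[u_1],[u_2]\rangle.
\end{equation}
If instead $\bar u_1$ and $u_2$ are outgoing, the left side is zero.

\emph{Isometry.} Let $u=R(\sigma+i0)f$. Near the compact set $\WF(u)$, the operators in \eqref{eq:factor} are microlocally scattering pseudodifferential operators. There $D_r+B_1$ is elliptic, by Lemma~\ref{lem:LAP}. Hence $(D_r-B)B^{1/2}u\in r^{l-2}L^2$, and $u$ is outgoing.

The same lemma shows that $(1-\Op(\kappa))B^{1/2}u$ decays rapidly for a suitable $\kappa$. So $[u]\in\Ran\Pi(\cR)$. Define $(F_j)$ by $[u]=\sum\Omega_jF_j$. Since $b=(\sigma-V_0)^{1/2}$ on $\cR$, Proposition~\ref{prop:PVM} and \eqref{eq:sum} give \eqref{eq:asymp} and uniqueness. By \eqref{eq:green},
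\[
\sum_j\|F_j\|^2=\|[u]\|^2=\im\langle u,f\rangle=\pi\langle\Sp(\sigma)f,f\rangle.
\]

\emph{Dense range.} Let $v_0\in\Ran\Pi(\cR)$. We first approximate it by $[\tilde u]$ with $\tilde u$ outgoing.

By Lemma~\ref{lem:class}(2) and its proof, there is $\ell'$, equal to $b$ outside a compact set, such that $|\ell'-b|<\nu_1/2$ and $W\ell'\ge cq^2$ on $\{b\ge2\nu_1\}$. There are no radial points in $\{2\nu_1\le b<7\nu_1\}$. Let
\[
m=e^{-C\ell'}\chi(\ell'),
\]
where $\chi$ is nonincreasing, equal to $1$ up to $5\nu_1$ and to $0$ beyond $6\nu_1$. For large $C$ we have $Wm\le-m$ on $\{b\ge2\nu_1\}$. Choose a function $c_0\ge0$ of $b$, supported in $\{b<3\nu_1\}$ and large on $\{b\le2\nu_1\}$. Then $Wm-2c_0m\le-m$ everywhere.

For $s\ge s_1$, solve
\[
\pa_sv=(i\hbar^{-1}B-\Op(c_0))v,\qquad v(s_1)=U(s_1)v_0.
\]
By the sharp G\aa rding inequality, $v$ is bounded and
\[
\pa_s\langle\Op(m)v,v\rangle\le-\langle\Op(m)v,v\rangle+C\hbar.
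\]
The initial value of $\langle\Op(m)v,v\rangle$ tends to zero as $s_1\to\infty$, because $m=0$ on $\cR$. Also $m\ge c$ on $\{b\le4\nu_1\}$. So for any symbol $a$ supported in that set and constant for large $|\mu|$,
\begin{equation}\label{eq:absorb}
\|\Op(a)v(s)\|\le o(1)\,e^{-(s-s_1)/4},
\end{equation}
where $o(1)$ refers to $s_1\to\infty$. Taking $a=c_0$ in Duhamel's formula gives $\sup_{s\ge s_1}\|v-Uv_0\|=o(1)$.

Let $\kappa$ be a function of $b$ that vanishes for $b\le3\nu_1$ and equals $1$ for $b\ge4\nu_1$. Let $\tilde u$ be $B^{-1/2}\Op(\kappa)v$, cut off to large $r$. Then
\[
(D_r-B)\Op(\kappa)v=-ir^{-1}\Op(W\kappa)v+O(r^{-2}).
\]
By \eqref{eq:absorb}, this expression and its $r$-derivative are $O(r^{-5/4})$ in $L^2(Y)$. By \eqref{eq:factor}, so is $\tilde f=(H-\sigma)\tilde u$. Thus $\tilde u$ is outgoing, and $\|[\tilde u]-v_0\|=o(1)$.

It remains to approximate $\tilde f$ by Schwartz functions. We have $\tilde f\perp\Epp$, since eigenfunctions are Schwartz. For Schwartz $f\perp\Epp$, the function $R(\sigma-i0)f$ has an outgoing complex conjugate. So $\langle R(\sigma-i0)f,\tilde f\rangle=\langle f,\tilde u\rangle$. Hence $\tilde u=R(\sigma+i0)\tilde f$ modulo $\Epp$. Take Schwartz $f_i\perp\Epp$ with $f_i\to\tilde f$ in $r^{-l}L^2$. By \eqref{eq:green},
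\[
\|[R(\sigma+i0)f_i]-[\tilde u]\|^2=\im\langle R(\sigma+i0)(f_i-\tilde f),f_i-\tilde f\rangle\to0.\qedhere
\]
\end{proof}

\begin{rem}
Suppose that $V_0$ is Morse, and take the $S_j$ to be single points. At a local minimum the model flow is a contraction, so $\Theta_j=\RR^k$ and the summand is $L^2(\RR^{n-1})$. At other critical points the basin is null, as in Corollary~\ref{cor:channels} below, and the summand is zero. We thus recover the parameter space of \cite[Theorem~10.1]{HMV2}, now at Hessian thresholds as well.
\end{rem}

\section{The time-dependent Schr\"odinger equation}\label{sec:time}

\subsection{Asymptotic completeness}
We are now in case (T), where $\cR=(0,\infty)\times K$.

\begin{thm}\label{thm:time}
Assume (L). The wave operators
\[
\Omega_j=\slim_{t\to\infty}e^{itH}S_t^*\chi_jJ_j(\log t)\quad\text{on }L^2(\Theta_j;L^2(\RR^{m_j}))
\]
exist, and $\bigoplus_j\Omega_j$ is unitary from $\mathcal K$ onto $\Hac$. It intertwines multiplication by the classical energy $\sE(\gamma_\theta(\infty))$ with $H$. For $\chi\in C_c(M)$,
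\begin{equation}\label{eq:av}
\slim_{t\to\infty}e^{itH}\chi(r/t,y)e^{-itH}=\Pi(\chi)\quad\text{on }\Hac.
\end{equation}
\end{thm}

\begin{proof}
For $a\in\CI_c(\cU)$ we have $H\hat a=\widehat{\sE a}+O(\hbar)$, and hence $H\Pi(a)=\Pi(\sE a)$. So $\Ran\Pi(\cR)$ reduces $H$, and $H=\Pi(\sE)$ on it. On this subspace \eqref{eq:av} follows from Proposition~\ref{prop:PVM} applied to $\chi\kappa$. In view of \eqref{eq:sum}, it remains to show that $\Ran\Pi(\cR)=\Hac$.

At a radial point, $\pa_\rho$ is a null vector of the linearized flow. It therefore lies in $\{\zeta=0\}$, and $d\sE(\pa_\rho)=\rho/2\ne0$. If $\ep_2$ and $\cN$ are small, then $\sE$ has no critical points on $I_s\cap\cN$. For $\theta\in\Theta_j$ and all large integers $i$, we have $\gamma_\theta(i)\in\cN$ and $\sE(\gamma_\theta(\infty))=\sE(\gamma_\theta(i))$. So null sets of energies pull back to null sets of $\theta$. This proves $\Ran\Pi(\cR)\subset\Hac$.

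For the converse, recall that $\Cv$ is closed and null. So it suffices to treat $\psi\in\Hac$ with spectral support in $[\sigma-\delta,\sigma+\delta]$, where $\sigma\notin\Cv$ and $\delta$ is small relative to the constant in \eqref{eq:coerc}. Put $u=e^{-itH}\psi$, and let
\[
f=(t^2+\varphi^2)^{1/2},\qquad\mathsf k=(t/f)^3.
\]
The expectation $\mathsf m(t)=\langle(\pa_tf+i[\Delta_g,f])u,u\rangle$ is bounded. The virial identity reads
\begin{multline*}
\mathsf m'(t)=\int\frac{\mathsf k}t\Bigl|2\langle d\varphi,Du\rangle-\frac\varphi tu\Bigr|^2\\
+\frac\varphi f\bigl(4\nabla^2\varphi(du,d\bar u)-2\langle d\varphi,dV\rangle|u|^2\bigr)-(\Delta_g^2f)|u|^2.
\end{multline*}
Here $Du=-i\,du$ and $\Delta_g^2f=O(t^{-1}r^{-2})$. Near infinity,
\[
2\langle d\varphi,Du\rangle-(\varphi/t)u=(1-\eta V_0)(2D_r-r/t)u+O(|d_\perp u|).
\]
So \eqref{eq:convex} gives $t\,\mathsf m'\ge c\,e_1(t)-Ce(u)$, where
\[
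e_1(t)=\int\mathsf k\Bigl(\Bigl|Du-\frac r{2t}u\,dr\Bigr|^2+|dV_0|^2|u|^2\Bigr).
\]
By the RAGE theorem, $e(u)$ tends to zero in Ces\`aro mean, and hence in logarithmic mean. Therefore $e_1+e(u)\to0$ along a sequence $t_i\to\infty$. We restrict to this sequence.

Let $u_0=\chi(r/\delta t)u$, with $\chi$ equal to $1$ on $[0,1]$ and to $0$ beyond $2$. This cutoff commutes with functions of $H$ in $\CI_c(\RR)$ up to $O(1/t)$. Thus
\[
\|(H-\sigma)u_0\|\le2\delta\|u_0\|+o(1),\qquad\|du_0\|\le\delta\|u_0\|+o(1),\qquad\||dV_0|u_0\|\to0.
\]
By \eqref{eq:coerc}, $u_0\to0$.

For initial data $\psi'\in\CI_c$ we have $\|re^{-itH}\psi'\|=O(t)$. By density, the part of $u$ in $\{r>Ct\}$ is uniformly small when $C$ is large. On the remaining region $\delta\le\rho\le C$, the fact that $e_1\to0$ says that $\hbar\,d(S_tu)\to0$ in $L^2$. Take $\kappa=1$ near the zero section over a slightly larger region. Then $\limsup_i\|\hat\kappa(\log t_i)\psi-\psi\|$ is as small as we please. Since $\hat\kappa\to\Pi(\kappa)$, we conclude that $\psi\in\Ran\Pi(\cR)$.
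\end{proof}

\subsection{Channels}
For a Borel set $S\subset K$, the range of $\Pi((0,\infty)\times S)$ is the \emph{channel} of states with asymptotic direction in $S$.

\begin{cor}\label{cor:channels}
Assume (L). The channel of $S$ is nonzero if and only if the outgoing classical orbits on the cone with limiting direction in $S$ have positive Liouville measure. It is zero if the Hessian of $V_0$ has a negative eigenvalue at every point of $S$.
\end{cor}

\begin{proof}
The first statement is Theorem~\ref{thm:local}, applied to a countable partition. Where the Hessian has a negative eigenvalue, the linearization of $W$ has a positive one. By the center-stable manifold theorem \cite[Theorem~III.7]{Shub}, the forward orbits staying in a small neighbourhood of such a point lie on a $C^1$ submanifold of positive codimension. Countably many such neighbourhoods cover $(0,\infty)\times S$, so its basin is null.
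\end{proof}

The next two results use a consequence of \eqref{eq:nu}. While $V_0\ge0$ along an orbit, $2\nu$ stays between its initial value and $2\sqrt\sE$, and $\dot\rho=2\nu-\rho$. So if initially $\rho$ is near $1$ and $\dot w$, $V_0$ are small, then $\rho$ stays near $1$ and $\dot\rho$ stays small.

\begin{prop}\label{prop:inflection}
Let $n=2$, and suppose that $V_0=y^3$ near $y=0$, where $y$ is arclength. Then the channel of $\{0\}$ is nonzero, although $0$ is not a local minimum.
\end{prop}

\begin{proof}
The angular equation is $\ddot y+(1+2\dot\rho/\rho)\dot y=-6y^2/\rho^2$. Consider the region $y>0$, $-y/2<\dot y<0$, with $y$ small and $\rho$ as above. On $\dot y=0$ we have $\ddot y<0$. On $\dot y=-y/2$,
\[
\tfrac d{ds}(\dot y+y/2)=(\tfrac12+2\dot\rho/\rho)y/2-6y^2/\rho^2>0.
\]
So an open set of orbits stays in this region. Along them $y$ decreases to a critical point of $V_0$, which must be $0$. Now apply Corollary~\ref{cor:channels}.
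\end{proof}

\subsection{A smooth potential with no asymptotic direction}
The potential below is modelled on the classical examples of spiralling gradient flows \cite{PdM}.

\begin{thm}\label{thm:counter}
There is a smooth potential on Euclidean $\RR^3$, homogeneous of degree zero near infinity and with $Z$ contained in a great circle, that has the following property. For some $\psi\in\Hac$ and $\chi\in C_c(M)$, the expectation
\[
\langle\chi(r/t,y)e^{-itH}\psi,e^{-itH}\psi\rangle
\]
has no limit as $t\to\infty$. In particular, Theorem~\ref{thm:time} is false without (L).
\end{thm}

\begin{proof}
Let $l$ and $\vartheta$ be latitude and longitude on the sphere. Put $\tau=1/l$ and $\varsigma=\tau-\vartheta$. Let $V_0=0$ for $l\le0$, and
\[
V_0=\ep_0\exp(-\tau-2\cos\varsigma)\qquad\text{for }0<l<1.
\]
Extend $V_0$ over the northern cap with nondegenerate critical points, keeping the small factor $\ep_0$. For $0<l<1$,
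\[
\nabla V_0=V_0\bigl((2\sin\varsigma-1)\nabla\tau-2\sin\varsigma\,\nabla\vartheta\bigr)\ne0.
\]
So $Z$ lies in the equator.

Fix a small $\delta>0$. Let $\Theta\subset\RR^3$ be the open set where $||w|-1|<\delta$, $|\varsigma-\pi/6|<\delta$ and $\tau>\tau_0$, for a branch of $\vartheta$ and a large $\tau_0$. Consider the orbits starting at rest in $\Theta$, and continue $\vartheta$ along them. Since $|\dot w|^2/4+V_0$ is nonincreasing, $\tau$ stays large. Also $|w|=1+O(\delta)$. The vector $\mathbf v=w+\dot w$ satisfies $\dot{\mathbf v}=-2\nabla V_0(w)$. We claim that the inequalities
\[
|\dot w|<e^{-\tau(w)/2},\qquad|\varsigma(\mathbf v)-\pi/6|<\delta
\]
persist.

Where $|\dot w|e^{\tau/2}=1$, its derivative is at most $-1+C\tau^2e^{-\tau/2}<0$. While the first inequality holds, $\tau$, $\vartheta$ and their gradients differ between $w$ and $\mathbf v$ by $O(\tau^3e^{-\tau/2})$. Now $\nabla\tau\perp\nabla\vartheta$ and $|\nabla\tau|=\tau^2/|w|$. So, with $o(1)$ referring to $\tau_0\to\infty$,
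\begin{align*}
\tfrac d{ds}\varsigma(\mathbf v)&=-2V_0|\nabla\tau|^2\bigl(2\sin\varsigma-1+o(1)\bigr),\\
\tfrac d{ds}\vartheta(\mathbf v)&=4V_0|\nabla\vartheta|^2\bigl(\sin\varsigma+o(1)\bigr).
\end{align*}
The first formula proves the claim. Since $V_0=\ep_0e^{-\vartheta}e^{-\varsigma-2\cos\varsigma}$, the second gives $\frac d{ds}e^{\vartheta(\mathbf v)}=c_1(1+O(\delta))$, with the same $c_1>0$ for all these orbits. Hence, for large $s$ and locally uniformly in the starting point,
\begin{equation}\label{eq:spiral}
\vartheta(w(s))=\log(c_1s)+O(\delta).
\end{equation}

Take $\tp=|\xi|^2+\chi_0(|w|)V_0$ and $\tp_1=0$, where $\chi_0\in\CI_c(0,\infty)$ equals $1$ on $[\frac12,2]$. For small $\ep_0$ this is a model with $k=3$, $m=0$ and $I_0=\{\xi=0\}$. Section~\ref{sec:model} did not use (L). For $F\in\CI_c(\Theta)$, the function $J(s)F$ is supported on the orbits just described, where $P=\tilde P$ for large $s$. So by \eqref{eq:cook},
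\[
\psi_F=\lim_{t\to\infty}e^{itH}S_t^*J(\log t)F
\]
exists, and $\|\psi_F\|=\|F\|$.

By \eqref{eq:CV} and \eqref{eq:growth}, $H\psi_F=\psi_{\sE F}$, where $\sE(\theta)=|\theta|^2/4+V_0(\theta)$. This function has no critical points, so $\psi_F\in\Hac$. Choose $\chi$ equal to $\cos\vartheta$ near the closure of the orbits. For $\|F\|=1$, \eqref{eq:spiral} shows that the expectation in the theorem is
\[
\int\cos\vartheta(w_\theta(\log t))\,|F(\theta)|^2\,d\theta+o(1)=\cos\log(c_1\log t)+O(\delta).
\]
For small $\delta$ this has no limit.
\end{proof}

\end{document}
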